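\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\renewcommand{\o}{\mathfrak o}
\newcommand{\W}{\mathcal W}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
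\newtheorem*{remark}{Remark}
\begin{document}
\title{A converse theorem for $\GL(2m)$ with unramified twists of rank $m$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a finite set of at least two places of a number field, including
the archimedean ones and not all complex. We show that, for a representation
of $\GL(2m)$, the twists of rank at most $m$ that are unramified outside $S$
control the ramified twists of the same ranks. We deduce that these twists
detect automorphy on $\GL(4)$, and on every $\GL(2m)$ for representations
unramified outside $S$. In particular, over a field other than $\Q$ with a real
place, the $\GL(4)$ converse theorem needs only everywhere unramified twists
from $\GL(1)$ and $\GL(2)$.
\end{abstract}
\maketitle

\section{introduction}\label{intro}
Consider a Fourier series $f(z)=\sum_{n\ge1}a_ne^{2\pi inz}$ whose Dirichlet
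series has the analytic properties of that of a newform of level $N$. The
functional equation makes $f$ modular for the group generated by
\[
\begin{pmatrix}1&1\\&1\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}1&\\N&1\end{pmatrix},
\]
which has infinite index in $\Gamma_0(N)$ for $N\ge5$. Weil \cite{Weil} obtained
the missing symmetries from twists by ramified characters. Conrey and Farmer
\cite{CF} proposed that an Euler product can replace those twists; see
\cite{BLZ} for recent progress. When the ground field has infinitely many
units, two opposite unipotent subgroups generate a lattice, and Li and Zhang
\cite{LZ} have used this to prove a $\GL(2)$ converse theorem with no ramified
twists. Our aim is to carry this phenomenon over to $\GL(2m)\times\GL(m)$.

Let $F$ be a number field with ad\`ele ring $\A$. Throughout,
$\pi=\bigotimes\pi_v$ is an irreducible admissible representation of $\GL_n(\A)$
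whose central character $\omega$ is trivial on $F^\times$ and whose Euler product
converges absolutely in a right half-plane. For an automorphic representation
$\tau$ of $\GL_r(\A)$, we call the completed Rankin--Selberg $L$-function
$\Lambda(s,\pi\times\tau)$ \emph{nice} if it and
$\Lambda(s,\tilde\pi\times\tilde\tau)$ extend to entire functions, bounded in
vertical strips, with
\[
\Lambda(s,\pi\times\tau)=\epsilon(s,\pi\times\tau)
\Lambda(1-s,\tilde\pi\times\tilde\tau).
\]
We refer to $r$ as the \emph{rank} of the twist.

Cogdell and Piatetski-Shapiro \cite{CPS1} proved that $\pi$ is cuspidal
automorphic if all of its cuspidal twists of rank at most $n-1$ are nice. That
hypothesis has been weakened in two directions. One may lower the rank to $n-2$
\cite{JPSS1,CPS2}, and Jacquet conjectured that $\lfloor n/2\rfloor$ is enough
(see \cite{CPS2}). Alternatively, for $n\ge3$ one may keep the rank $n-1$ and use
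only twists that are unramified outside a fixed finite set $S$; then $\pi$ agrees
with an automorphic representation at almost all places. This is
\cite[Theorem~3]{CPS1}, from which Booker and Krishnamurthy \cite{BK} removed a
class number hypothesis in the case of everywhere unramified twists. The theorem
of \cite{CPS2} uses twists ramified at infinitely many primes, while those of
\cite{CPS1,BK} use the full rank.

Here we make both reductions at once. Let $n=2m\ge4$, and let $S$ be a finite
set of places such that
\begin{equation}\label{hypS}
\text{$S$ contains the archimedean places, $|S|\ge2$, and some place in $S$ is
not complex.}
\end{equation}
Suppose that $\Lambda(s,\pi\times\tau)$ is nice for the cuspidal $\tau$ of rank at
most $m$ that are unramified outside $S$. We show in Theorem~\ref{main1} that it
is then nice for every cuspidal $\tau$ of rank at most $m$ that has no ramified
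place in common with $\pi$ outside $S$. In Theorem~\ref{main2} we conclude that
\begin{itemize}
\item for every $m$, if $\pi$ is unramified outside $S$ then it is cuspidal
automorphic;
\item for $m=2$ and arbitrary ramification, $\pi$ agrees with an automorphic
representation at the places in $S$ and at all places where it is unramified.
\end{itemize}
For example, over a real quadratic field a representation of $\GL(4)$ of any
conductor can be tested against unramified Hecke characters and cusp forms on
$\GL(2)$ of level one. Over $\Q$ one may use the characters and $\GL(2)$ cusp
forms whose conductor is a power of $2$. Since $S$ can be enlarged, the first
statement also contains the even rank case of Jacquet's conjecture, in the form
where all twists are allowed.

To explain the method, take $F=\Q$. For a primitive row vector, the additive
twists of a Whittaker series on $\GL(m)$ are obtained by inserting a rational
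unipotent element, which has the effect
\begin{equation}\label{addtwist}
W\!\begin{pmatrix}h&\\&I_m\end{pmatrix}\longmapsto
\psi(\beta h_{m1})\,W\!\begin{pmatrix}h&\\&I_m\end{pmatrix},
\qquad\beta=1/q.
\end{equation}
After we take a Whittaker coefficient in $h$, the operation \eqref{addtwist}
becomes the action of $\begin{psmallmatrix}1&\beta\\&1\end{psmallmatrix}$ in a
representation of $\GL(2)$. The same operation on the other side of the
functional equation becomes the opposite unipotent group. The unramified twists
therefore give functions invariant under two opposite unipotent groups over the
$S$-integers, and hence under a congruence subgroup. Their levels are unbounded,
because we need all of the Whittaker coefficients in order to tell different
$\tau$ apart, and the main difficulty is to determine their nebentypus
characters. We do this with a local identity, Proposition~\ref{local}, which is
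where the degree $2m$ of the Euler product is used.

That a unipotent translate of a fixed vector detects ramified twists was shown
for $\GL(3)\times\GL(2)$ by Booker, Krishnamurthy and Lee \cite{BKL1}, and
extended in \cite{BKL2} and in Nelson's contribution to \cite{FP}.
Lemma~\ref{test} is the version of this that we need. The use of
Vaserstein's theorem follows \cite{LZ}, and the sum evaluated in
Proposition~\ref{local} is of the kind found in the Birch lemma of \cite{KMS}.
For $m=2$ our representation of $\GL(2)$ is carried by the Shalika coefficient
of \cite{JS2}; a related symmetry underlies the reciprocity formula of
\cite{BLM}.

\section{preliminaries}\label{prelim}
Fix a non-trivial character $\psi$ of $F\backslash\A$ and a finite set $S$ of
places containing the archimedean ones. Write $\A=F_S\times\A^S$, let $\o_S$ be
the ring of $S$-integers, and put $\hat\o=\prod_{v\notin S}\o_v$. Let $N_r$ be the
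upper unipotent subgroup of $\GL_r$, with its character
$\psi(n)=\psi(\sum n_{i,i+1})$. We embed $\GL_r$ in the upper left corner of
$\GL_n$. Let $A_+$ be the group of positive real scalars, so that
$\GL_r(\A)=\GL_r(\A)^1\times A_+$. The standard basis of $F^n$ is
$b_1,\ldots,b_n$, with dual basis $b_1^*,\ldots,b_n^*$.

Let $\W_v$ be the $\psi_v$-Whittaker model of the induced representation of
Langlands type with quotient $\pi_v$, taking smooth vectors at the archimedean
places. Let $\W=\W_S\otimes\W^S$ be the global Whittaker space, and write $gW$ for
the right translate of $W$ by $g$. Every linear form $\ell$ on $\W$ that we use
has the property that $g\mapsto\ell(gW)$ is smooth. If $\ell$ is invariant under
the rational points of a unipotent group $H$, and $\chi$ is a character of
$[H]=H(F)\backslash H(\A)$, we put
\[
\ell_{H,\chi}(W)=\int_{[H]}\ell(hW)\chi(h)^{-1}\,dh,
\]
where $[H]$ has volume one.

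Let $P$ and $Q$ be the stabilizers in $\GL_n$ of $b_n^*$ and $b_1$, and set
\[
U(W)=\sum_{\gamma\in N_n(F)\backslash P(F)}W(\gamma),\qquad
V(W)=\sum_{\gamma\in N_n(F)\backslash Q(F)}W(\gamma).
\]
These series converge absolutely, locally uniformly under translation. Both have
Whittaker coefficient $W(1)$, and their constant terms along the standard maximal
parabolic subgroups vanish \cite[\S12]{JPSS1}, \cite[\S6]{CPS1}. For a non-zero
covector $\eta$ and a non-zero vector $y$, put $U^\eta(W)=U(\gamma W)$ and
$V^y(W)=V(\gamma'W)$, where $\gamma,\gamma'\in\GL_n(F)$ satisfy
$b_n^*\gamma=\eta$ and $\gamma'y=b_1$. These depend only on the lines through
$\eta$ and $y$.

For $0\le r\le n-2$, let $Y_r$ be the unipotent radical of the standard
parabolic subgroup of type $(r+1,1,\ldots,1)$, and define
\[
D_r=\bigl(U-V^{b_{r+1}}\bigr)_{Y_r,\psi}.
\]
Thus $D_0=0$. We recall some facts from \cite{CPS1,CPS2,Cog}. One has
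\begin{equation}\label{projU}
U_{Y_r,\psi}(W)=\sum_{\gamma\in N_r(F)\backslash\GL_r(F)}W(\gamma).
\end{equation}
Each of the two terms of $D_r(hW)$ is a function on
$\GL_r(F)\backslash\GL_r(\A)$ that is rapidly decreasing for fixed $|\det h|$. Let
$\tau$ be an irreducible generic space of automorphic forms on $\GL_r(\A)$,
consisting of unitary cusp forms or of Eisenstein series induced from unitary
cuspidal data. If $W\in\W$ and $\varphi\in\tau$ are pure tensors, then the integrals
of the two terms against $\varphi(h)|\det h|^{s-(n-r)/2}$ converge absolutely for
$\Re s\gg0$ and $\Re s\ll0$, respectively. They are equal to
\begin{equation}\label{unfold}
e(s;W,\varphi)\Lambda(s,\pi\times\tau)\quad\text{and}\quad
e(s;W,\varphi)\epsilon(s,\pi\times\tau)\Lambda(1-s,\tilde\pi\times\tilde\tau),
\end{equation}
where $e(s;W,\varphi)$ is the product over $v$ of the quotients
$\Psi_v(s;W_v,W_{\varphi,v})/L(s,\pi_v\times\tau_v)$, and
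\[
\Psi_v(s;W,W')=\int_{N_r(F_v)\backslash\GL_r(F_v)}W(h)W'(h)
|\det h|^{s-(n-r)/2}\,dh.
\]
Almost all of these quotients are $1$. At each place they are entire and have no
common zero as the data vary, and the archimedean $\Psi_v$ are bounded at infinity
in vertical strips \cite{JPSS3,Jac}.

The following is the spectral inversion step of Cogdell and Piatetski-Shapiro
\cite{CPS2}, \cite[Lecture~5]{Cog}.

\begin{proposition}\label{inversion}
Let $1\le r\le n-2$.
\begin{enumerate}
\item If all cuspidal twists of $\pi$ of rank at most $r$ are nice, then $D_r=0$.
\item If those that are unramified outside $S$ are nice, then $D_r(hW)=0$ for all
$h\in\GL_r(\A)$ and all $W\in\W$ fixed by $\GL_r(\hat\o)$.
\end{enumerate}
\end{proposition}
\noindent
The proof of (1) consists in showing that $h\mapsto D_r(hW)$ is orthogonal to each
cusp form and Eisenstein series. It gives (2) as well, since the function is then
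automatically orthogonal to every representation that ramifies outside $S$.

For the opposite direction, let $\mathcal N$ be the field of meromorphic functions
on $\C$ that are quotients of bounded holomorphic functions on every vertical
strip. If $g\in\mathcal N$ is entire, then $\log|g|$ has a positive harmonic
majorant on every strip. Taking wide strips gives
$\log|g(s)|\le C_\delta e^{\delta|\Im s|}$ on any fixed strip, for every
$\delta>0$. Hence the Phragm\'en--Lindel\"of principle applies, and
\begin{equation}\label{PL}
\text{$\Lambda(s,\pi\times\tau)$ is nice if it is entire, lies in $\mathcal N$ and
satisfies the functional equation.}
\end{equation}

\begin{lemma}\label{nice}
Let $\tau$ be as in \eqref{unfold}. Suppose that for every $s_0\in\C$ there are
pure tensors $W,\varphi$ with $e(s_0;W,\varphi)\ne0$ and
\[
\int_{\GL_r(F)\backslash\GL_r(\A)^1}D_r(haW)\varphi(ha)\,dh=0
\quad\text{for all }a\in A_+.
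\]
Then $\Lambda(s,\pi\times\tau)$ is nice.
\end{lemma}
\begin{proof}
The two expressions in \eqref{unfold} are Mellin transforms of the same function of
$a$, absolutely convergent in opposite half-planes. They therefore extend to the
same entire function, bounded in vertical strips. This gives the meromorphic
continuation, the functional equation and holomorphy at $s_0$. Since
$e(s;W,\varphi)\in\mathcal N$, we may apply \eqref{PL}.
\end{proof}

Next we separate the spectral components of a function for which only some
Whittaker coefficients are known. Let $\sigma$ be a unitary cuspidal
representation, trivial on $A_+$, of a Levi subgroup of $\GL_r$ (possibly $\GL_r$
itself). Let $I(\lambda)$, for $\lambda$ on the unitary axis, be the associated
family of induced representations of $A_+\backslash\GL_r(\A)$. They are irreducible
and generic, and the Eisenstein series $E(\cdot,\lambda)$ has a non-zero Whittaker
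coefficient for almost all $\lambda$. For a smooth rapidly decreasing function $f$
on $A_+\GL_r(F)\backslash\GL_r(\A)$, define $\hat f(\lambda)\in I(\lambda)$ by
$\langle\hat f(\lambda),\phi\rangle=\langle f,E(\phi,\lambda)\rangle$.

\begin{lemma}\label{separate}
Let $T$ be a finite set of finite places, and suppose that the Whittaker function
of $f$ vanishes on $\GL_r(\A^T)$. Suppose also that
$\hat f(\lambda)\in\xi_\lambda\otimes I^T(\lambda)$, where
$\xi_\lambda\in I_T(\lambda)$ is not annihilated by the Whittaker functional. Then
$\hat f(\lambda)=0$ for almost all $\lambda$.
\end{lemma}
\begin{proof}
Choose a finite set $T'$ of places, disjoint from $T$ and containing the
archimedean ones, such that $f$ is spherical outside $T\cup T'$. Let $\mathcal H$
be the closed subspace of $L^2$ generated by $f$ under $\GL_r(F_{T'})$ and the
spherical Hecke algebras outside $T\cup T'$. Let
$\kappa\in C_c^\infty(\GL_r(F_{T'}))$ be finite on both sides under a maximal
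compact subgroup. The value at $1$ of the Whittaker function of $\kappa f'$ is an
$L^2$-continuous function of $f'\in\mathcal H$, so it vanishes on $\mathcal H$.

By \cite{JS1,MW}, the Hecke eigenvalues outside $T\cup T'$ separate the points of the
$L^2$ spectrum of $\GL_r$. By the spectral theorem, $\mathcal H$ therefore contains
the wave packet $\int_BE(\hat f(\lambda),\lambda)\,d\lambda$ for every
sufficiently small ball $B$ about a parameter in general position. Shrinking $B$,
we find that the Whittaker function of $E(\kappa\hat f(\lambda),\lambda)$ vanishes
at $1$. If $\hat f(\lambda)\ne0$, then by irreducibility the vectors
$\kappa\hat f(\lambda)$ include the product of $\xi_\lambda$, an arbitrary
$K$-finite vector at $T'$, and the spherical vector elsewhere. This is impossible
when $E(\cdot,\lambda)$ has a non-zero Whittaker coefficient.
\end{proof}

Finally we need a form of the exchange of roots of \cite[\S7.1]{GRS} that keeps
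track of the vector outside $S$. Write $n=r+k$ with $k\ge2$, and rename the
standard basis $e_1,\ldots,e_r,f_1,\ldots,f_k$. Let $R$ be the subgroup of $\GL_n$
fixing $f_1$ and $f_k^*$. Both $U$ and $V^{f_1}$ are $R(F)$-invariant. For
$d\in\Z$, give $e_i$ the \emph{level} $i+d$ and $f_j$ the level $j$. Let $H_d$ be
the group of $g\in R$ such that each non-zero entry of $g-1$ has its row of smaller
level than its column. It has the character
\[
\psi_0(g)=\psi\Bigl(\sum_{i<r}g_{e_i,e_{i+1}}+\sum_{j<k}g_{f_j,f_{j+1}}\Bigr).
\]
Since $H_{1-r}=Y_rN_r$, we have
\begin{equation}\label{whitD}
\bigl(U-V^{f_1}\bigr)_{H_{1-r},\psi_0}(W)=\int_{[N_r]}D_r(nW)\psi(n)^{-1}\,dn.
\end{equation}
Let $\J_d$ be the space of $(H_d(\A^S),\psi_0)$-coinvariants of $\W^S$. Then
$\ell_{H_d,\psi_0}$ factors through $\W_S\otimes\J_d$.

Put $C=H_d\cap H_{d-1}$. Then $H_{d-1}=CX$ and $H_d=CZ$, where $X$ and $Z$ are the
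vector groups with coordinates
\[
x_j=g_{e_{j-d},f_j},\qquad z_j=g_{f_{j-1},e_{j-d}}
\qquad(2\le j\le k,\ 1\le j-d\le r).
\]
If we give $e_i$ the level $i+d-\frac12$, then $X$ and $Z$ account for the entries
with level difference $\frac12$, and $C$ for those with difference at least $1$.
Hence $X$ and $Z$ normalize $(C,\psi_0)$, their commutators lie in $C$, and
\begin{equation}\label{pairing}
\psi_0([x,z])=\psi\Bigl(\sum_j x_j(z_{j+1}-z_j)\Bigr),
\end{equation}
where an undefined coordinate is read as $0$. This pairing is perfect.

\begin{lemma}\label{exchange}
The formula $\T_d\xi=\int_{Z(\A^S)}z\xi\,dz$ defines an isomorphism
$\T_d:\J_d\to\J_{d-1}$, which is a tensor product of local isomorphisms. If $\ell$
is $R(F)$-invariant and $\xi\in\J_d$, then
\[
\ell_{H_d,\psi_0}(\W_S\otimes\xi)=0\iff
\ell_{H_{d-1},\psi_0}(\W_S\otimes\T_d\xi)=0.
\]
\end{lemma}
\begin{proof}
Lift $\xi$ to the $(C(\A^S),\psi_0)$-coinvariants, on which $X(\A^S)$ and $Z(\A^S)$
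commute up to the scalars \eqref{pairing}. Let $X_0$ be a compact open subgroup of
$X(\A^S)$ fixing $\xi$, and let $Z_0$ be its annihilator. The image of $z\xi$ in
$\J_{d-1}$ vanishes for $z\notin Z_0$, so $\T_d$ is well defined. Averaging over
$Z_0$, we may assume that $\xi$ is fixed by both $X_0$ and $Z_0$. Then $\T_d\xi$ is
the class of $\operatorname{vol}(Z_0)\xi$, and the analogous integral over $X$
inverts $\T_d$ up to a constant.

By symmetry it remains to show that $\ell_{CZ,\psi_0}$ vanishes on
$\W_S\otimes\xi$ if and only if $\ell_{C,\psi_0}$ does. The ``if'' part holds because
$Z(\A)=Z(F)Z(F_S)Z_0$. For the converse, Fourier expansion on $[Z]$ gives
\[
\ell_{C,\psi_0}(W_S\otimes\xi)
=\sum_{x\in X(F)}\ell_{CZ,\psi_0}(x_SW_S\otimes x^S\xi).
\]
The terms with $x^S\notin X_0$ vanish, and in the others $x^S\xi=\xi$.
\end{proof}

\section{$\GL_{2m}\times\GL_m$}\label{middle}
In this section $n=2m\ge4$, $r=k=m$, and $S$ satisfies \eqref{hypS}. We assume that
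\begin{equation}\label{hyp}
\text{$\Lambda(s,\pi\times\tau)$ is nice for all cuspidal $\tau$ of rank at most
$m$ unramified outside $S$.}
\end{equation}
Call a place $v\notin S$ \emph{good} if $\pi_v$ is unramified and $\psi_v$ has
conductor $\o_v$. At such a place, $W_v^0$ denotes the normalized spherical
Whittaker function.

\subsection{An action of $\GL_2$}\label{action}
Embed $\GL_2$ in $\GL_{2m}$ by
$\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\mapsto
\begin{psmallmatrix}aI_m&bI_m\\cI_m&dI_m\end{psmallmatrix}$, and write
\[
u(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad
\bar u(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\qquad
a(y)=\begin{pmatrix}y&\\&1\end{pmatrix}.
\]
The group $H_0$ is the unipotent radical of a parabolic subgroup of type
$(2,\ldots,2)$, and $\psi_0$ is $\psi$ of the sum of the traces of the superdiagonal
blocks. Thus $\GL_2$ normalizes $(H_0,\psi_0)$, and $\J_0$ is a smooth
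representation of $\GL_2(\A^S)$ with central character $\omega^S$. Let
$\T:\J_0\to\J_{1-m}$ be the composite of the maps $\T_d$.

\begin{lemma}\label{equiv}
We have $\T u(x)=u(x)\T$ and $\T a(y)=|y|^{-m(m-1)/2}a(y)\T$. At a good place, if
$\lambda_1\ge\cdots\ge\lambda_m$ and
$\varpi^\lambda=\diag(\varpi^{\lambda_1},\ldots,\varpi^{\lambda_m})\in\GL_m(F_v)$,
then $\T$ takes the class of $\varpi^\lambda W_v^0$ to a non-zero multiple of the
class of $\varpi^\lambda W_v^0$.
\end{lemma}
\begin{proof}
Consider the step from $d\le0$ to $d-1$. The groups $C$, $X$ and $Z$ fix both $e_1$
and $f_1$, so their conjugates by $u(x)$ lie in $R$. For the half-integral levels
used above, the entries of $u(x)$ have level difference $\frac12-d>0$. It follows
that $u(x)$ normalizes $(C,\psi_0)$ and that $[u(x),z]\in C$ for $z\in Z$. Moreover
$\psi_0([u(x),z])=1$: this is clear for $d<0$, and for $d=0$ the value is
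$\psi(x\sum z_j-x\sum z_j)$. Also $u(x)$ commutes with $X$. This proves the first
formula. The second is a change of variables, since $a(y)^{-1}za(y)$ has
coordinates $yz_j$ and the dimensions of the groups $Z$ add up to $m(m-1)/2$.

The vector $\varpi^\lambda W_v^0$ is fixed by the lattices
$\ord x_j\ge\lambda_{j-d}$ and $\ord z_j\ge-\lambda_{j-d}$. For dominant $\lambda$,
each of these is the annihilator of the other under \eqref{pairing}, which gives
the last assertion.
\end{proof}

Let $\W_S^*$ be the space of linear forms $\mu$ on $\W_S$ such that
$g\mapsto\mu(gW)$ is continuous on $\GL_2(F_S)$ for each $W$, with the action
$(g\mu)(W)=\mu(g^{-1}W)$. Define $\iota^\pm:\J_0\to\W_S^*$ by
\[
\iota^+(\xi)(W_S)=U_{H_0,\psi_0}(W_S\otimes\xi),\qquad
\iota^-(\xi)(W_S)=V^{f_1}_{H_0,\psi_0}(W_S\otimes\xi).
\]
The map $\iota^+$ commutes with the upper triangular subgroup of $\GL_2(F)$, and
$\iota^-$ with the lower triangular subgroup.

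Let $\V\subset\J_0$ be the subspace such that $\T\V$ is spanned by the classes of
$hW$, with $h\in\GL_m(\A^S)$ and $W\in\W^S$ fixed by $\GL_m(\hat\o)$. It is a
restricted tensor product of local spaces $\V_v$. It is stable under
$a(\A^{S\times})$ and fixed pointwise by $a(\hat\o^\times)$, because $a(y)$ is
central in $\GL_m$. At a good place, $\V_v$ contains the class $\xi_v^0$ of
$W_v^0$, which is fixed by $\GL_2(\o_v)$. By \eqref{hyp},
Proposition~\ref{inversion}(2), \eqref{whitD} and Lemma~\ref{exchange},
\begin{equation}\label{agree}
\iota^+(\xi)=\iota^-(\xi)\quad\text{for all }\xi\in\V.
\end{equation}

To compute with $\iota^+$ we use the space $\K_v$ of functions
\[
\phi(h)=|\det h|^{-(m-1)/2}W(h)\qquad(h\in\GL_m(F_v),\ W\in\W_v).
\]
Let $\overline\K_v$ be its space of $(N_m(F_v),\psi_v)$-coinvariants under right
translation. Applying $\T$ and then restricting to $\GL_m$ gives a map
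$\J_{0,v}\to\overline\K_v$. By Lemma~\ref{equiv}, it carries $u(x)$ and $a(y)$ to the
operators
\begin{equation}\label{kirillov}
u(x)\phi(h)=\psi_v(xh_{m1})\phi(h),\qquad a(y)\phi(h)=\phi(yh).
\end{equation}
By \eqref{projU} and Lemma~\ref{exchange}, $\iota^+$ vanishes on any pure tensor
whose component at $v$ has image $0$ in $\overline\K_v$.

\subsection{A local identity}\label{sec-local}
Fix a good place and drop it from the notation. Let $\p=\varpi\o$ be the maximal
ideal, $q$ its norm, and $K=\GL_m(\o)$. Put $t=a(\varpi^{-1})$, and let $\Theta_j$
be the average of $u(x)$ over $x\in\p^{-j}$. On $\K$, the operator $\Theta_j$ is
multiplication by the characteristic function of $\{h_{m1}\in\p^j\}$.

\begin{proposition}\label{local}
There is a vector $\xi'\in\V$, fixed by $u(\o)$ and $\bar u(\p^m)$, such that
\[
\Theta_{m-1}\xi'+\omega(\varpi)t^{m+1}\xi^0-q\,t^{m-1}(1-\Theta_1)\xi^0
\]
has image $0$ in $\overline\K$.
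\end{proposition}
\begin{proof}
We construct a function $\phi^1\in\K$ and compute the class of
$\Theta_{m-1}\phi^1$ in two ways.

\emph{Construction of $\phi^1$.} For a right $K$-invariant $\phi\in\K$, form the
series
\[
\hat\phi(z)=\sum_{\lambda_1\ge\cdots\ge\lambda_m}
\delta^{-1/2}(\varpi^\lambda)\phi(\varpi^\lambda)s_\lambda(z_1,\ldots,z_m),
\]
where $\delta$ is the modular character of the Borel subgroup of $\GL_m$ and
$s_\lambda$ is the Schur function. By Shintani's formula \cite{Shi}, the spherical
Hecke operator with Satake transform $G$ multiplies $\hat\phi$ by $G(z^{-1})$. In
particular $t$ multiplies it by $z_1\cdots z_m$. Let $\phi^0\in\K$ correspond to
$W^0$, and let $\alpha_1,\ldots,\alpha_{2m}$ be the Satake parameters of $\pi$. The
same formula and Cauchy's identity give
\[
\hat\phi^0=\prod_{j=1}^mE(z_j)^{-1},\qquad
E(z)=\prod_{i=1}^{2m}(1-q^{-1/2}\alpha_iz)=\sum_{i=0}^{2m}E_iz^i,\qquad
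E_{2m}=q^{-m}\omega(\varpi).
\]
Let $\phi^1$ be the right $K$-invariant Whittaker function that is supported on the
matrices whose last row is a primitive vector of $\o^m$ and satisfies
\begin{equation}\label{phi1}
\phi^1\!\begin{pmatrix}g&\\&1\end{pmatrix}
=q^{-m(m-1)/2}\,\phi^0\!\begin{pmatrix}\varpi^{-m}g&\\&1\end{pmatrix}
\qquad(g\in\GL_{m-1}(F_v)).
\end{equation}
Thus $\phi^1(\varpi^\lambda)=0$ unless $\lambda_m=0$ and $\lambda_{m-1}\ge m$, and
\[
\hat\phi^1=\sum_{\nu_1\ge\cdots\ge\nu_{m-1}\ge0}q^{-|\nu|/2}s_\nu(\alpha)\,
s_{(\nu_1+m,\ldots,\nu_{m-1}+m,0)}(z).
\]
Write $\Alt$ for antisymmetrization in $z_1,\ldots,z_m$. Cauchy's identity in the
first $m-1$ variables gives
\[
\frac{\hat\phi^1}{\hat\phi^0}
=\frac{\Alt\bigl(z_1^{2m-1}z_2^{2m-2}\cdots z_{m-1}^{m+1}E(z_m)\bigr)}
{\Alt\bigl(z_1^{m-1}z_2^{m-2}\cdots z_{m-1}\bigr)}
=\sum_{i=0}^mE_i\,s_{(m,\ldots,m,i)}(z)+(-1)^{m-1}E_{2m}(z_1\cdots z_m)^{m+1},
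\]
since the terms with $m<i<2m$ have a repeated exponent. In particular $\phi^1$ is a
Hecke translate of $\phi^0$, so it lies in $\K$. The sum over $i\le m$ corresponds to
a Hecke operator supported on the $g$ for which $g^{-1}$ and $\varpi^mg$ are
integral. By the Iwasawa decomposition, its value on $\phi^0$ is equal in
$\overline\K$ to a combination of the translates $\varpi^\lambda\phi^0$ with
$0\ge\lambda_1\ge\cdots\ge\lambda_m\ge-m$. For these $\lambda$ the vector
$\varpi^\lambda W^0$ is fixed by $u(\o)$ and $\bar u(\p^m)$. By Lemma~\ref{equiv},
there is therefore $\xi'\in\V$, fixed by these two groups, such that
\[
\xi'+\omega(\varpi)t^{m+1}\xi^0\quad\text{has image}\quad(-1)^{m-1}q^m\phi^1.
\]
Since $\Theta_{m-1}$ fixes $t^{m+1}\xi^0$, it remains to prove that
\begin{equation}\label{goal}
\Theta_{m-1}\phi^1=(-q)^{1-m}\,t^{m-1}(1-\Theta_1)\phi^0
\quad\text{in }\overline\K.
\end{equation}
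Let $x=(x_1,\ldots,x_m)$ denote the last row of $h$. Averaging over the unipotent
radical of the mirabolic subgroup of $\GL_{m+1}$ shows that $\K$ is stable under
multiplication by Schwartz functions of $x$. We may therefore cut
$\Theta_{m-1}\phi^1$ into pieces according to $x$, which is primitive with
$x_1\in\p^{m-1}$.

\emph{The pieces that vanish.} Put $\mu_j=\min_{l\le j}\ord x_l$, so that
$\mu_1\ge m-1$ and $\mu_m=0$. Unless
\begin{equation}\label{stair}
\ord x_j=m-j\quad\text{for all }j,
\end{equation}
there is a largest $j<m$ with $\mu_j\ge\mu_{j+1}+2$. Then
$i=\ord x_{j+1}$ is at most $m-2$. Hence the rows that fail \eqref{stair} form a
finite disjoint union of sets
\[
\Omega=\bigl\{x:x_1\in\p^{m-1},\ x_1,\ldots,x_j\in\p^{i+2},\
(0,\ldots,0,x_{j+1},\ldots,x_m)\in\o^\times y+\p^m\o^m\bigr\},
\]
where $y=(0,\ldots,0,y_{j+1},\ldots,y_m)$ is primitive and
$\ord y_{j+1}=i\le m-2$. For $b\in\p^{-i-1}$ put $n_b=1+be_jy\in N_m(F_v)$. These
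elements form a group that preserves $\Omega$, and $\psi(n_b)=\psi(by_{j+1})$ is a
non-trivial character of it. We claim that $\phi^1(hn_b)=\phi^1(h)$ for
$x\in\Omega$, which implies that this piece vanishes in $\overline\K$.

Write $x=cy+x'$ with $c\in\o^\times$ and $x'\in\p^{i+2}\o^m$. Choose $l>j$ with
$x_l\in\o^\times$, and put
\[
w=e_j-(x_j/x_l)e_l,\qquad b'=b/(c+bx_j),\qquad \sigma=1+b'wx.
\]
Then $xw=0$, and
\[
\sigma^{-1}n_b=1+b(e_j-w)y-b'wx'\equiv1\pmod\p.
\]
Hence $\phi^1(hn_b)=\phi^1(h\sigma)=\psi\bigl(b'(hw)_{m-1}\bigr)\phi^1(h)$. If
$\phi^1(h)\ne0$ then $h=n\varpi^\lambda k$ with $n\in N_m(F_v)$, $k\in K$,
$\lambda_m=0$ and $\lambda_{m-1}\ge m$. The last coordinate of $kw$ is $xw=0$, so
$(hw)_{m-1}\in\p^m$. This proves the claim.

\emph{The remaining piece.} Let $\phi^2$ be the part of $\phi^1$ on which
\eqref{stair} holds, and let $\phi^3=t^{m-1}(1-\Theta_1)\phi^0$. Both are supported
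where $\ord x_1=m-1$ and $x$ is bounded. For any $\phi\in\K$ with such support, define
\[
\phi^\natural(x_1,g)=\int_{F_v^{m-1}}
\phi\!\left(\begin{pmatrix}0&g\\x_1&0\end{pmatrix}
\begin{pmatrix}1&y\\&I_{m-1}\end{pmatrix}\right)\psi(-y_1)\,dy,
\]
where $\o$ has volume one. If $\phi^\natural=0$, then $\phi$ is annihilated by the
$\psi^{-1}$-weighted average over a large compact subgroup of the first row of $N_m$,
so it vanishes in $\overline\K$. Right translation by $\diag(1,n')$, with
$n'\in N_{m-1}(F_v)$, replaces $g$ by $gn'$ in $\phi^\natural$. For
$\ord x_1=m-1$, only integral $y$ contribute to $\phi^{3\natural}$, so
\[
\phi^{3\natural}(x_1,g)=\phi^0\bigl(\diag(\varpi^{1-m}g,1)\bigr).
\]

For $\phi^2$, the argument is
$h=\begin{psmallmatrix}0&g\\x_1&x_1y\end{psmallmatrix}$, where
$y_j=\theta_1\cdots\theta_j$ and $\theta_j=x_{j+1}/x_j$ has absolute value $q$. Here
$dy=q^{(m-1)(m-2)/2}\,d\theta$. Let $k\in K$ have columns
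$e_j-\theta_j^{-1}e_{j+1}$ for $j<m$, and last column $x_m^{-1}e_m$. Then
\[
hk=\begin{pmatrix}g\,n_\theta\diag(-\theta_1^{-1},\ldots,-\theta_{m-1}^{-1})
&x_m^{-1}ge_{m-1}\\0&1\end{pmatrix},
\]
where $n_\theta\in N_{m-1}(F_v)$ has superdiagonal
$(-\theta_2,\ldots,-\theta_{m-1})$ and no other off-diagonal entries. By
\eqref{phi1},
\[
\phi^1(h)=q^{-m(m-1)/2}\,\psi(g_{m-1,m-1}/x_m)\,\phi^{3\natural}(x_1,gn_\theta).
\]
When this is non-zero, the last row of $gn_\theta$ has entries in $\p^{m-1}$. The
entries of $n_\theta^{-1}$ lie in $\p^{2-m}$, so the factor
$\psi(g_{m-1,m-1}/x_m)$ is then $1$. It follows that, in $\overline\K$,
\[
\phi^2=q^{1-m}\int_{|\theta_1|=\cdots=|\theta_{m-1}|=q}
\psi(-\theta_1-\cdots-\theta_{m-1})\,d\theta\cdot\phi^3=(-q)^{1-m}\phi^3.
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Additive twists}\label{sec-add}
Let $\cA$ be the space of functions $\Phi:\GL_2(\A^S)\to\W_S^*$ that are right
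invariant under an open subgroup and satisfy $\Phi(\gamma g)=\gamma\Phi(g)$ for
$\gamma\in\GL_2(F)$. The group $\GL_2(\A^S)$ acts on $\cA$ by right translation. By
strong approximation, $\Phi$ is determined by its values at the elements $a(y)$.
Since the ray class groups are finite, $\cA=\bigoplus_\chi\cA_\chi$, where $\chi$
runs over the characters of finite order of $\A^{S\times}$ that are trivial on
$F^\times$, and the center acts on $\cA_\chi$ by $\omega^S\chi$.

\begin{lemma}\label{auto}
For each $\xi\in\V$ there is a unique $\Phi_\xi\in\cA$ such that, for all $x\in\A^S$
and $y\in\A^{S\times}$,
\[
\Phi_\xi(u(x)a(y))=\iota^+(u(x)a(y)\xi),\qquad
\Phi_\xi(\bar u(x)a(y))=\iota^-(\bar u(x)a(y)\xi).
\]
\end{lemma}
\begin{proof}
By \eqref{agree}, $\iota^+(\xi)$ is fixed by $u(\mathfrak a)$ and
$\bar u(\mathfrak a)$ for some non-zero ideal $\mathfrak a\subset\o_S$. As $|S|\ge2$,
these groups generate a subgroup of finite index in $\SL_2(\o_S)$, by the theorem of
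Vaserstein \cite{Vas,Lie}. Under \eqref{hypS}, every such subgroup is a congruence
subgroup, by Serre \cite{Ser}. On the vectors of $\W_S^*$ that are fixed by a
congruence subgroup, the action of $\SL_2(F)$ extends to a smooth action of
$\SL_2(\A^S)$. Put
\[
\Phi_\xi(ga(y))=g\,\iota^+(a(y)\xi)\qquad(g\in\SL_2(\A^S)).
\]
This is equivariant for $\SL_2(F)$ and $a(F^\times)$, and right invariant under
$a(\hat\o^\times)$. It is right invariant under an open subgroup of $\SL_2(\A^S)$
because $F^\times\backslash\A^{S\times}/\hat\o^\times$ is finite. The two formulas
follow from \eqref{agree} on approximating $x$ by elements of $F$.
\end{proof}

Two consequences of these formulas will be used. First, if an element $u(x)$,
$\bar u(x)$ or $a(y)$ fixes $\xi$, then it fixes $\Phi_\xi$. Second, suppose that
$p_i$ are elements of the form $u(x)a(y)$, that $\xi_i\in\V$, and that $\iota^+$
vanishes on every $a(y)$-translate of $\sum c_ip_i\xi_i$. Then
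$\sum c_ip_i\Phi_{\xi_i}=0$. Let $\Phi_{\xi,\chi}$ denote the component of $\Phi_\xi$
in $\cA_\chi$.

\begin{lemma}\label{neben}
If $\xi\in\V$ and $\chi\ne1$, then $\Phi_{\xi,\chi}$ is fixed by $\SL_2(\A^S)$. It
vanishes unless $\omega^S\chi$ is trivial on $\hat\o^\times$.
\end{lemma}
\begin{proof}
We may assume that $\xi$ is a pure tensor. Choose a good place $v$ such that
$\xi_v=\xi_v^0$, $\chi_v$ is unramified and $\chi_v(\varpi)\ne1$, and use the
notation of \S\ref{sec-local} there. Put $\Phi=\Phi_{\xi,\chi}$, and define $\Phi'$ in
the same way with $\xi_v$ replaced by $\xi'$. Proposition~\ref{local} gives
\begin{equation}\label{rel}
\Theta_{m-1}\Phi'+\omega_v(\varpi)t^{m+1}\Phi-q\,t^{m-1}(1-\Theta_1)\Phi=0.
\end{equation}
Both $\Phi$ and $\Phi'$ are fixed by the diagonal matrices in $\GL_2(\o)$, since they
are fixed by $a(\o^\times)$ and $\omega_v\chi_v$ is unramified. Hence $\Phi$ is fixed
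by $\GL_2(\o)$, and $\Phi'$ by the subgroup $K_0(\p^m)$ of matrices with lower left
entry in $\p^m$. The set $u(\p^{1-m})K_0(\p^m)$ is an Iwahori subgroup, and
$\Theta_{m-1}\Phi'$ is the average of $\Phi'$ over it. So $\Theta_{m-1}\Phi'$ is fixed
by $\bar u(\p^m)$.

Let $T_\p$ be the usual Hecke operator. From its coset representatives,
\[
q\,\Theta_1\Phi=t\,T_\p\Phi-\omega_v(\varpi)\chi_v(\varpi)\,t^2\Phi.
\]
Both $t^{m-1}\Phi$ and $t^mT_\p\Phi$ are fixed by $\bar u(\p^m)$. By \eqref{rel}, so is
\[
\omega_v(\varpi)\bigl(1-\chi_v(\varpi)\bigr)t^{m+1}\Phi.
\]
Thus $\Phi$ is fixed by $\bar u(\p^{-1})$ as well as by $\GL_2(\o)$, and therefore by
$\SL_2(F_v)$. By strong approximation, the stabilizer in $\SL_2(F)$ of any value
$\Phi(g)$ is then dense in $\SL_2(F_S)$. By continuity $\Phi(g)$ is fixed by all of
$\SL_2(F)$, which means that $\Phi$ is fixed by $\SL_2(\A^S)$. It is also fixed by
$a(\hat\o^\times)$, hence by $\GL_2(\hat\o)$, and this gives the last assertion.
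\end{proof}

For an ideal $\q=\prod\p_v^{c_v}$ of $\o_S$, let $\beta_\q\in\A^S$ have components
$\varpi_v^{-c_v}$ for $v\mid\q$ and $0$ elsewhere. The next result takes the place of
the functional equation for additive twists.

\begin{proposition}\label{additive}
Let $\q$ be a product of good primes. There is a product $\q'$ of good primes, coprime
to $\q$, such that
\[
(\iota^+-\iota^-)\bigl(u(\beta_\q)\xi-u(\beta_{\q'})\xi\bigr)=0
\]
for every pure tensor $\xi\in\V$ with $\xi_v=\xi_v^0$ for all $v\mid\q\q'$.
\end{proposition}
\begin{proof}
Let $\mathcal X$ be the set of $\chi\ne1$ for which $\omega^S\chi$ is trivial on
$\hat\o^\times$. This set is finite and independent of $\xi$, and its members are
unramified at the good places. We can therefore choose $\q'$ with
$\chi(\q')=\chi(\q)$ for all $\chi\in\mathcal X$.

For $x\in F_v\setminus\o_v$ we have
\[
u(x)=x^{-1}\,\bar u(x^{-1})a(x^2)\begin{pmatrix}x^{-1}&1\\-1&0\end{pmatrix},
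\]
and the last matrix lies in $\SL_2(\o_v)$. We apply this at each $v\mid\q$. The center
acts on $\xi$ by $\omega^S$ and on $\Phi_{\xi,\chi}$ by $\omega^S\chi$, so
Lemma~\ref{auto} gives
\[
\iota^+(u(\beta_\q)\xi)=\sum_\chi\Phi_{\xi,\chi}(u(\beta_\q)),\qquad
\iota^-(u(\beta_\q)\xi)=\sum_\chi\chi(\q)^{-1}\Phi_{\xi,\chi}(u(\beta_\q)).
\]
By Lemma~\ref{neben}, the difference is
$\sum_{\chi\in\mathcal X}(1-\chi(\q)^{-1})\Phi_{\xi,\chi}(1)$. This is unchanged when
$\q$ is replaced by $\q'$.
\end{proof}

We next check that these additive twists detect every ramified representation. At a
good place, let $K_1(\p^c)$ and $K^1(\p^c)$ be the groups of $k\in\GL_m(\o)$ with
$e_m^*k\equiv e_m^*$ and $ke_1\equiv e_1\pmod{\p^c}$, respectively. Let $\tau_v$ be
an irreducible generic representation of $\GL_m(F_v)$ of conductor $\p^c$. Its
$K_1(\p^c)$-fixed vectors form a line, spanned by a Whittaker function
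$W^{\rm ess}$ with $W^{\rm ess}(1)=1$, and it has no non-zero $K_1(\p^j)$-fixed
vector for $j<c$ \cite{JPSS2,Mat}. Let $w$ be the long Weyl element. The involution
$g\mapsto w\,{}^tg^{-1}w$ exchanges the two groups, and it exchanges $\tau_v$ and
$\tilde\tau_v$. Hence the $K^1(\p^c)$-fixed vectors also form a line, spanned by a
Whittaker function $W^\dagger$ with $W^\dagger(1)=1$.

\begin{lemma}[cf.\ \cite{BKL1,BKL2,FP}]\label{test}
If $c\ge1$, then $\Psi_v(s;u(\varpi^{-c})W_v^0,W^\dagger)$ is a non-zero constant
multiple of $L(s,\pi_v\times\tau_v)$.
\end{lemma}
\begin{proof}
Define a $\tau_v$-valued function $G$ on the column vectors in $(\o/\p^c)^m$ by
$G(ke_1)=kW^\dagger$ for $k\in\GL_m(\o)$, and $G=0$ on imprimitive vectors. Its
Fourier transform $\hat G(y)=\sum_x\psi_v(\varpi^{-c}yx)G(x)$, a function of row
vectors, satisfies $\hat G(yk^{-1})=k\hat G(y)$. For $0\le j\le c$, the vector
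$\hat G(\varpi^je_m^*)$ is therefore fixed by $K_1(\p^{c-j})$, so it vanishes for
$j\ge1$. Since $\hat G\ne0$, it follows that $\hat G(e_m^*)$ is a non-zero multiple of
$W^{\rm ess}$.

By the Iwasawa decomposition, the integral is a non-zero constant times
\[
\sum_{\lambda_m\ge0}\delta^{-1}(\varpi^\lambda)W_v^0(\varpi^\lambda)\,
\hat G(\varpi^{\lambda_m}e_m^*)(\varpi^\lambda)\,q^{-|\lambda|(s-m/2)},
\]
and only $\lambda_m=0$ contributes. Write
$L(s,\tau_v)=\prod_{j<m}(1-\gamma_jq^{-s})^{-1}$, allowing $\gamma_j=0$. For
$\lambda_m=0$ we have
$W^{\rm ess}(\varpi^\lambda)=\delta^{1/2}(\varpi^\lambda)s_\lambda(\gamma)$ by
\cite{Mat,Miy}. The sum is thus a non-zero multiple of
\[
\sum_\lambda s_\lambda(\alpha)s_\lambda(\gamma)q^{-|\lambda|s}
=\prod_{i,j}(1-\alpha_i\gamma_jq^{-s})^{-1},
\]
which is $L(s,\pi_v\times\tau_v)$ because $\pi_v$ is unramified.
\end{proof}

We can now state the main result of this section.

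\begin{theorem}\label{main1}
Let $n=2m\ge4$, and assume \eqref{hypS} and \eqref{hyp}. Let $\Sigma$ be the set of
places $v\notin S$ at which $\pi_v$ is ramified. Then $\Lambda(s,\pi\times\tau)$ is
nice for every cuspidal automorphic representation $\tau$ of rank at most $m$ that is
unramified at the places in $\Sigma$.
\end{theorem}

\subsection{Proof of Theorem~\ref{main1}}
Let $\tau$ have rank $l\le m$. We may assume that it is unitary and trivial on $A_+$,
and that its conductor $\q$ outside $S$ is not $\o_S$. Niceness does not depend on
$\psi$, so we may choose $\psi$ such that the primes dividing $\q$ are good. Let $\q'$
be given by Proposition~\ref{additive}, and let $T$ be the set of primes dividing
$\q\q'$.

Let $W\in\W$ be a pure tensor that is fixed by $\GL_m(\hat\o)$ and has $W_v=W_v^0$ at
all good places. Fix $a\in A_+$ and put
\[
f_\q(h)=D_m\bigl(ha\,u(\beta_\q)W\bigr)\qquad(h\in\GL_m(\A)^1).
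\]
We regard $f_\q$ as a function on $A_+\GL_m(F)\backslash\GL_m(\A)$, and define
$f_{\q'}$ in the same way. By Proposition~\ref{additive}, Lemmas~\ref{equiv}
and~\ref{exchange}, and \eqref{whitD}, the Whittaker function of $f=f_\q-f_{\q'}$
vanishes on $\GL_m(\A^T)$.

The matrix $u(x)$ is the product of $1+xe_1f_1^*$ and an element of $Y_m$ on which
$\psi$ is trivial. Hence $f_\q$ is right invariant under $K^1(\p_v^{c_v})$ for
$v\mid\q$, and it is spherical at the primes dividing $\q'$. Similarly $f_{\q'}$ is
spherical at the primes dividing $\q$.

Apply Lemma~\ref{separate} to the representation
$\sigma=\tilde\tau\otimes1\otimes\cdots\otimes1$ of $\GL_l\times\GL_1^{m-l}$. Each
$I(\lambda)$ has conductor $\q$ outside $S$. Therefore $\hat f_{\q'}(\lambda)=0$,
while the component of $\hat f_\q(\lambda)$ at $T$ lies on the line spanned by the
vectors $W^\dagger$ at $\q$ and the spherical vectors at $\q'$. The lemma gives
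$\hat f_\q(\lambda)=0$ for almost all $\lambda$, and so for all $\lambda$ by
continuity.

It follows that the vanishing condition of Lemma~\ref{nice} holds for
$u(\beta_\q)W$ and every form $\varphi$ in the complex conjugate of the space
$E(I(\lambda),\lambda)$. Fix $\lambda$ for which this space is generic, and let
$s_0\in\C$. We can arrange that $e(s_0;u(\beta_\q)W,\varphi)\ne0$ as follows. At
$v\in S$ the data are unrestricted. At $v\mid\q$ we use Lemma~\ref{test}, and at the
other good places we use spherical vectors. At the remaining places, the local
representation of $\GL_m(F_v)$ is generated by its spherical vector. So some $W_v$
gives a non-zero quotient at $s_0$ against that vector, and we may average it over
$\GL_m(\o_v)$.

If $l=m$, Lemma~\ref{nice} completes the proof. If $l<m$, it shows after a shift in
$s$ that
\[
\Lambda(s,\pi\times\tau)\prod_{j=1}^{m-l}\Lambda(s+it_j,\pi)
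\]
is nice for almost all real $(t_1,\ldots,t_{m-l})$. Now $\Lambda(s,\pi)$ is nice by
\eqref{hyp}, so $\Lambda(s,\pi\times\tau)$ lies in $\mathcal N$ and satisfies the
functional equation. It is holomorphic at any given $s_0$, since we can choose the
$t_j$ with $\Lambda(s_0+it_j,\pi)\ne0$. By \eqref{PL} it is nice.
\qed

\section{$\GL_n\times\GL_r$ for $r>n/2$}\label{high}
To apply the converse theorem of \cite{CPS2} when $n\ge6$, we must pass to twists of
higher rank. Write $n=r+k$ with $2\le k<r$, and suppose that \emph{all} cuspidal
twists of $\pi$ of rank less than $r$ are nice. By Proposition~\ref{inversion}(1),
\begin{equation}\label{lower}
D_{n-j}=0\quad\text{for }k<j\le n.
\end{equation}
Let $H=H_{k-r}$, in the notation of Section~\ref{prelim}. Here $e_1$ has level at most
$0$, $f_1$ has level $1$, and $e_r$ and $f_k$ have the maximal level $k$. Thus $H$
fixes each of $e_1$, $f_1$, $e_r^*$ and $f_k^*$. We say that a matrix $B\in M_n(F)$
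\em{represents} a character of a unipotent group if the character is given by
$g\mapsto\psi(\tr B(g-1))$.

\begin{lemma}\label{chain}
Let $y$ be a non-zero vector and $\eta$ a non-zero covector, both fixed by $H$. Suppose
that $\eta B^jy=0$ for $0\le j<k$ whenever $B$ represents $\psi_0$ on $H$. Then
$U^\eta_{H,\psi_0}=V^y_{H,\psi_0}$.
\end{lemma}
\begin{proof}
The form $\ell=U^\eta-V^y$ is invariant under the rational stabilizer of $(y,\eta)$. We
expand it one column at a time. By a \emph{chain} of length $j$ we mean a sequence
$\mathbf c=(\eta_1,\ldots,\eta_j)$ in which $\eta_1=\eta$ and $\eta_i$ is a non-zero
linear form on $L_{i-1}$, where $L_0=F^n$ and $L_i=\ker\eta_i$, and such that
$y\in L_{j-1}$. Choose $x_i\in L_{i-1}$ with $\eta_i(x_i)=1$. Let $Y_{\mathbf c}$ be
the group of matrices acting trivially on $L_{j-1}$ and on $L_{i-1}/L_i$ for $i<j$, and
put
\[
\psi_{\mathbf c}(g)=\psi\Bigl(\sum_{i<j}\eta_{i+1}\bigl((g-1)x_i\bigr)\Bigr),
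\qquad\ell_{\mathbf c}=\ell_{Y_{\mathbf c},\psi_{\mathbf c}}.
\]
Let $H_{\mathbf c}$ be the stabilizer of $\mathbf c$ in $H$. We prove by descending
induction on $j$ that
\begin{equation}\label{ind}
(\ell_{\mathbf c})_{H_{\mathbf c},\psi_0}=0.
\end{equation}
The case $j=1$ is the lemma.

Suppose first that $\eta_j(y)\ne0$, as is always the case when $j=n$. Take $x_j$ to be
a multiple of $y$, and use a basis of $L_j$ followed by $x_j,\ldots,x_1$. In this basis
$(Y_{\mathbf c},\psi_{\mathbf c})$ becomes $(Y_{n-j},\psi)$, and $\ell_{\mathbf c}$ is
a translate of $D_{n-j}$. If $j>k$, it vanishes by \eqref{lower}. If $j\le k$, we claim
that $\psi_0$ and $\psi_{\mathbf c}$ differ on the normal subgroup
$H\cap Y_{\mathbf c}$ of $H_{\mathbf c}$, which implies \eqref{ind}. If not, the two
linear forms defining them agree on the intersection of the Lie algebras, so a single
matrix $B$ represents both. Since $B$ represents $\psi_{\mathbf c}$, we have
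$BL_i\subset L_{i-1}$ and $Bx_i\in x_{i-1}+L_{i-1}$ for $2\le i\le j$. Hence
$\eta B^{j-1}x_j=1$, contrary to the hypothesis.

Suppose next that $y\in L_j$. Then the group $\Hom(L_{j-1}/L_j,L_j)$ fixes $y$, and we
may expand $\ell_{\mathbf c}$ in a Fourier series along it. The constant term includes
an integration over the unipotent radical of the stabilizer of $L_j$. Since
$y\in L_j\subset\ker\eta$, it vanishes by the cuspidality of $U$ and $V$. Thus
$\ell_{\mathbf c}=\sum\ell_{\mathbf c'}$, summed over the chains $\mathbf c'$ of
length $j+1$ that extend $\mathbf c$, and the series converges absolutely and locally
uniformly. Collecting the terms into $H_{\mathbf c}(F)$-orbits, we get
\[
(\ell_{\mathbf c})_{H_{\mathbf c},\psi_0}(W)
=\sum_{\mathbf c'\bmod H_{\mathbf c}(F)}
\int_{H_{\mathbf c'}(\A)\backslash H_{\mathbf c}(\A)}
(\ell_{\mathbf c'})_{H_{\mathbf c'},\psi_0}(hW)\psi_0(h)^{-1}\,dh,
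\]
which is $0$ by induction.
\end{proof}

\begin{proposition}\label{raise}
Let $n/2<r\le n-2$. If all cuspidal twists of $\pi$ of rank less than $r$ are nice,
then so are those of rank $r$.
\end{proposition}
\begin{proof}
Let $M_i$ be the span of the basis vectors of level at most $i$, and let $B$ represent
$\psi_0$ on $H$. Consider an entry of $B$ whose row is not $f_1$ and has larger level
than its column. It is $1$ in the positions $(e_{i+1},e_i)$ and $(f_{j+1},f_j)$, and
$0$ otherwise. Since $f_1\in M_1$, it follows that $BM_i\subset M_{i+1}$ for $i\ge0$,
and that $Bf_j\in f_{j+1}+M_j$ for $j<k$. Thus, for $0\le j<k$,
\[
B^je_1\in M_{k-1}\quad\text{and}\quad B^jf_1\in f_{j+1}+M_j.
\]
Lemma~\ref{chain} therefore applies to the pairs $(e_1,f_k^*)$, $(e_1,e_r^*)$ and
$(f_1,e_r^*)$, giving
\[
U^{f_k^*}_{H,\psi_0}=V^{e_1}_{H,\psi_0}=U^{e_r^*}_{H,\psi_0}=V^{f_1}_{H,\psi_0}.
\]
By Lemma~\ref{exchange} and \eqref{whitD}, the Whittaker function of
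$h\mapsto D_r(hW)$ vanishes identically for every $W$. By Lemma~\ref{separate} with $T$
empty, the function $h\mapsto D_r(haW)$ on $\GL_r(F)\backslash\GL_r(\A)^1$ is
orthogonal to all cusp forms. The result now follows from Lemma~\ref{nice}.
\end{proof}

\begin{theorem}\label{main2}
Let $F$ be a number field and $S$ a finite set of places satisfying \eqref{hypS}. Let
$m\ge2$, and let $\pi$ be an irreducible admissible representation of $\GL_{2m}(\A)$
with automorphic central character, whose Euler product converges absolutely in a right
half-plane. Suppose that $\Lambda(s,\pi\times\tau)$ is nice for every cuspidal
automorphic representation $\tau$ of $\GL_r(\A)$, $1\le r\le m$, that is unramified
outside $S$.
\begin{enumerate}
\item If $\pi$ is unramified outside $S$, then $\pi$ is cuspidal automorphic.
\item If $m=2$, then there is an automorphic representation $\Pi$ of $\GL_4(\A)$ such
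that $\Pi_v\cong\pi_v$ for all $v\in S$ and all $v$ at which $\pi_v$ is unramified.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the following theorem of Cogdell and Piatetski-Shapiro \cite{CPS2}. Let $n\ge4$
and let $\Sigma$ be a finite set of finite places. If the cuspidal twists of $\pi$ of
rank at most $n-2$ that are unramified at $\Sigma$ are nice, then $\pi$ agrees outside
$\Sigma$ with an automorphic representation, and $\pi$ is cuspidal automorphic when
$\Sigma$ is empty.

Take $\Sigma$ as in Theorem~\ref{main1}. When $m=2$, that theorem supplies the required
twists, which proves (2). When $\Sigma$ is empty, it shows that all cuspidal twists of
rank at most $m$ are nice. Applying Proposition~\ref{raise} for $r=m+1,\ldots,2m-2$ in
turn, we obtain (1).
\end{proof}

\begin{remark}
Two cases are not covered by our argument. The first is that of everywhere unramified
twists when $F$ is $\Q$ or totally imaginary, since there \eqref{hypS} requires one
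finite place in $S$. The second is that of $m\ge3$ with $\pi$ ramified outside $S$.
Theorem~\ref{main1} applies in that case, and reduces the converse theorem to the form
of Jacquet's conjecture in which the twists are unramified at a given finite set of
places. Proposition~\ref{raise}, however, uses twists of arbitrary ramification.
\end{remark}

\end{document}
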